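\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CP}{\mathcal P}
\newcommand{\D}{\nabla}
\newcommand{\dd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ex}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cyl}{\mathbf C}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity of optimal nematic droplets]{Partial Regularity of Optimal Nematic Liquid Crystal Droplets}
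\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider drops of nematic liquid crystal in $\R^3$ which minimize, at fixed volume, the Oseen--Frank energy plus an elliptic anchoring energy. No restriction is placed on the shape or on the size of the drop. We prove that the boundary of every optimal drop is locally made of one $C^{1,\alpha}$ sheet, or of two $C^{1,\alpha}$ sheets which may touch, outside a closed singular set. The Minkowski dimension of this set is strictly smaller than two.
\end{abstract}

\maketitle

\noindent{\small 2020 Mathematics Subject Classification: 49Q20, 49N60, 49Q10, 76A15.}

\section{Introduction and statements}

The energy of a drop of nematic liquid crystal surrounded by an isotropic fluid has the form
\begin{equation}\label{classical}
\int_\Omega W(u,\D u)\,dx+\int_{\dd\Omega}\varphi(u,\nu)\,d\HH^2 ,
\end{equation}
where $\Omega\subset\R^3$ is the region occupied by the drop, $\nu$ is its outer normal and $u:\Omega\to\mathbb S^2$ is the director field. Both $\Omega$ and $u$ are unknown, and only the volume of $\Omega$ is prescribed. The model case is given by the Oseen--Frank and Rapini--Papoular densities
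\begin{align}
W(u,\D u)&=k_1(\dive u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2\label{OF}\\
&\qquad+(k_2+k_4)\big(\operatorname{tr}(\D u)^2-(\dive u)^2\big),\notag\\
\varphi(u,\nu)&=\mu\big(1+\lambda(u\cdot\nu)^2\big),\qquad \mu>0.\label{RP}
\end{align}

In 1989 E.G. Virga \cite{Vi} studied the optimal shape for a uniform director. In 1996 F.H. Lin and C.C. Poon \cite{LP} treated the full problem in the class of convex drops, obtaining existence of a minimizer and partial regularity of the director. Q. Li and C. Wang \cite{LiW} later replaced convexity with a uniformity condition on the domains, and F.H. Lin and C. Wang \cite{LW} related droplet energies to Ericksen's model. Z. Geng and F.H. Lin \cite{GL} analysed planar drops with tangential anchoring. In \cite[Section 1.1]{GL} they express the expectation that \eqref{classical}, their Problem A, admits an existence and partial regularity theory with no convexity assumption. More recently A. Giacomini and S. Paparini \cite{GP} proved existence in a class of drops that are allowed to have inner boundaries, across which the director may jump, and showed that this is a natural extension of the problem posed on regular domains. The boundaries in their class are rectifiable sets. To our knowledge, no regularity of the optimal shape was known in three dimensions without an a priori geometric constraint.

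Here we prove the partial regularity of the optimal shape, inner boundaries included. The closest regularity results concern the Mumford--Shah functional (see \cite{AFP}) and the thermal insulation problem of L. Caffarelli and D. Kriventsov \cite{CK,Kr}. In both cases the surface energy is isotropic. In \eqref{classical} the anisotropy is determined by the unknown trace of $u$. Moreover, where the drop touches itself the two sheets carry different traces, and so they minimize two \emph{different} anisotropic areas under a non-crossing constraint.

We work under the following assumptions. Let $M\subset\R^N\setminus\{0\}$ be a compact smooth manifold without boundary. One can take $M=\mathbb S^2$, or $M=\{n\otimes n:n\in\mathbb S^2\}$ for line fields. For $z\in M$, $W(z,\cdot)$ is a quadratic form on $\R^{N\times3}$ whose coefficients are Lipschitz in $z$, and for some $L\ge1$
\begin{equation}\label{HW}
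W(z,\xi)\ge L^{-1}|\xi|^2\quad\text{if the columns of $\xi$ are tangent to $M$ at $z$}.
\end{equation}
We let $\CA$ be the class of even, positively one-homogeneous functions $\Phi$ on $\R^3$ such that $\|\Phi\|_{C^{2,1}(\{1/2\le|\nu|\le2\})}\le L$ and
\begin{equation}\label{HA}
\Phi(\nu)\ge L^{-1},\qquad D^2\Phi(\nu)\xi\cdot\xi\ge L^{-1}|\xi|^2\qquad\text{for }|\nu|=1,\ \xi\perp\nu .
\end{equation}
On the surface density we assume that, for $z,z'\in M$,
\begin{equation}\label{Hphi}
\varphi(z,\cdot)\in\CA,\qquad|\varphi(z,\nu)-\varphi(z',\nu)|\le L|z-z'||\nu| .
\end{equation}
For \eqref{OF}, condition \eqref{HW} amounts to the strict Ericksen inequalities $2k_1>k_2+k_4$, $k_2>|k_4|$, $k_3>0$. For the homogeneous extension of \eqref{RP}, the eigenvalues of $D^2_\nu\varphi$ on $\nu^\perp$ are $\mu(1-\lambda t^2)$ and $\mu(1+2\lambda-3\lambda t^2)$, with $t=u\cdot\nu$. Hence \eqref{Hphi} holds exactly when $-\frac12<\lambda<1$, which is the interior of the range where the density is convex.

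We allow inner boundaries, as in \cite{GP}, and describe a drop by extending $u$ by zero, as is customary for Robin problems \cite{BG}. We set $W(0,\cdot)=0$, $\varphi(0,\cdot)=0$ and
\begin{equation}\label{F}
\FF(u;A)=\int_AW(u,\D u)\,dx+\int_{A\cap J_u}\big[\varphi(u^+,\nu_u)+\varphi(u^-,\nu_u)\big]\,d\HH^2,
\end{equation}
with $\FF(u)=\FF(u;\R^3)$. For a Lipschitz drop this is \eqref{classical}. An inner boundary is the limit of a thin gap, and it is paid for on both sides.

\begin{definition}
A map $u\in SBV(\R^3;\R^N)$ is admissible if $u\in M\cup\{0\}$ a.e. and $\FF(u)<\infty$. Given $V>0$, the constrained problem is
\begin{equation}\label{Pc}\tag{$P_c$}
I(V)=\min\big\{\FF(u):\ u\text{ admissible},\ |\{u\ne0\}|=V\big\}.
\end{equation}
\end{definition}

Let $K$ be the support of the restriction of $\HH^2$ to $J_u$. Outside $K$ the map $u$ is locally of class $H^1$, so that locally it either vanishes or takes values in $M$. The \emph{drop} $\Omega$ is the open set of points outside $K$ at which the second case occurs.

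\begin{definition}\label{regular}
A point of $K$ is \emph{regular} if it has a neighborhood in which $\HH^2(K\setminus J_u)=0$ and, in suitable orthonormal coordinates, one of the following holds:
\begin{itemize}
\item[(i)] $\Omega=\{x_3<f_1(x')\}$ and $K$ is the graph of $f_1$;
\item[(ii)] $\Omega=\{x_3<f_1(x')\}\cup\{x_3>f_2(x')\}$ with $f_1\le f_2$, and $K$ is the union of the two graphs.
\end{itemize}
Here $f_1,f_2$ are of class $C^{1,\alpha}$, and $\alpha$ is the exponent of Theorem \ref{sheets}. The remaining points of $K$ form the closed \emph{singular set} $\Sigma$.
\end{definition}

Our main theorem reads as follows.

\begin{theorem}\label{main}
Assume \eqref{HW}--\eqref{Hphi}. There exist $\alpha,\eta>0$, depending only on $M,W,\varphi$, with the following property. For every $V>0$ problem \eqref{Pc} has a solution, and for every solution $u$:
\begin{itemize}
\item[a)] $\Omega$ is bounded, $\dd\Omega=K$, $\HH^2(K\setminus J_u)=0$, and $u\in H^1(\Omega;M)\cap C^{0,1/2}_{loc}(\Omega)$;
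\item[b)] near every point of $\dd\Omega\setminus\Sigma$ the boundary consists of one or two $C^{1,\alpha}$ sheets as in Definition \ref{regular}, and on the nematic side of each sheet $u$ is of class $C^{0,1/2}$ up to the boundary;
\item[c)] $\Sigma$ has upper Minkowski dimension at most $2-\eta$.
\end{itemize}
\end{theorem}

The existence statement is in the spirit of \cite{GP}, and we include a short proof in our setting. The regularity statements use only the local minimality property of Definition \ref{Lmin}. We do not treat strong anchoring or non-elliptic surface densities, and we make no claim about the optimal values of $\alpha$ and $\eta$.

The paper follows the order of the proof. Section 2 removes the volume constraint and introduces pairs of almost minimizing sets. In Section 3 we exploit the fact that any part of the drop can be replaced by isotropic fluid. This yields a Sobolev inequality which holds however irregular $J_u$ is. Section 4 shows that the oscillation of $u$ decays faster than its critical rate in balls where the drop is close in measure to half-spaces. The principle that bulk energy becomes negligible near a flat interface, by comparison with a flat problem, comes from \cite{AFP} and, for two-phase problems, from \cite{FJ,EL}. Thanks to the Sobolev inequality, our decay estimate contains no error term coming from the shape of the boundary, and this allows us to treat bulk and surface separately. Section 5 proves an excess improvement for two ordered sheets with different anisotropies. In Section 6 the two estimates are combined into an $\e$-regularity theorem, and in Section 7 we prove Theorem \ref{main} by a porosity argument.

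\section{Preliminary notation and definitions}

We write $x=(x',x_3)$ and denote by $B_r(x)$ the balls of $\R^3$ and by $D_r(x')$ the discs of $\R^2$. Constants $c,C$ depend only on $M,W,\varphi$, unless a subscript indicates otherwise. For $BV$ functions and sets of finite perimeter we refer to \cite{AFP,Ma}. Inclusions between rectifiable sets are meant up to $\HH^2$-null sets, and $\dd E$ is the support of the perimeter measure of $E$.

Let $\Pi$ be the nearest point projection onto $M$. For $z\in M$, $\Pi_z=D\Pi(z)$ is the orthogonal projection onto the tangent space. Replacing $W(z,\xi)$ by $W(z,\Pi_z\xi)+|\xi-\Pi_z\xi|^2$ does not change $\FF$. So we may assume that \eqref{HW} holds for all $\xi$ and that
\begin{equation}\label{Wproj}
W(z,\Pi_z\xi)\le W(z,\xi).
\end{equation}
If $\Phi\in\CA$, then $\Phi-c|\cdot|$ and $C|\cdot|-\Phi$ are convex. Hence for every unit vector $\nu_0$ and every $\nu\in\R^3$
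\begin{equation}\label{ell}
c\,(|\nu|-\nu\cdot\nu_0)\le\Phi(\nu)-D\Phi(\nu_0)\cdot\nu\le C(|\nu|-\nu\cdot\nu_0).
\end{equation}

We shall use Ambrosio's theorem \cite[Theorems 4.7 and 4.8]{AFP}: if $\|v_j\|_\infty+\|\D v_j\|_2+\HH^2(J_{v_j})$ is bounded, then a subsequence converges in $L^1_{loc}$ to some $v\in SBV_{loc}$, with $\D v_j\rightharpoonup\D v$ in $L^2$ and $\HH^2(J_v)\le\liminf\HH^2(J_{v_j})$.

\subsection{Removing the volume constraint}

\begin{definition}\label{Lmin}
An admissible map $u$ is a $\Lambda$-minimizer if $\FF(u)\le\FF(v)+\Lambda|\{u\ne v\}|$ for every admissible $v$.
\end{definition}

\begin{theorem}\label{existence}
Problem \eqref{Pc} has a solution, and every solution is a $\Lambda$-minimizer with $\Lambda=I(V)/V$.
\end{theorem}

\begin{proof}
A dilation by $s$ multiplies the two terms of $\FF$ by $s$ and $s^2$. Therefore the infimum satisfies
\begin{equation}\label{scaling}
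I(tV)\ge\min\{t^{2/3},1\}\,I(V)\qquad\text{for }t\ge0 .
\end{equation}
This gives the $\Lambda$-minimality of solutions. Also $I(V)>0$, by the isoperimetric inequality.

Next we check lower semicontinuity. Consider the continuous fields $X:M\cup\{0\}\to\R^3$ such that $X(z)\cdot\nu\le\varphi(z,\nu)$ for all $z,\nu$. For $a\ne b$ we have
$$\varphi(a,\nu)+\varphi(b,\nu)=\sup_X\,(X(a)-X(b))\cdot\nu .$$
Indeed the supremum is attained at $X(z)=(\chi_a(z)-\chi_b(z))D_\nu\varphi(z,\nu)$, where $\chi_a,\chi_b$ are cut-off functions at $a$ and $b$ with disjoint supports. Thus the surface density is jointly convex. By \cite[Theorem 5.22]{AFP} the surface term is then lower semicontinuous along sequences as in Ambrosio's theorem. The bulk term is so as well, by convexity.

We conclude by concentration-compactness. Let $u_j$ be a minimizing sequence. The sets $\{u_j\neq0\}$ have bounded perimeters, so by the relative isoperimetric inequality each of them has a fixed amount of volume in some unit cube. After translations, $u_j\to u$ in $L^1_{loc}$ with $|\{u\ne0\}|=tV$ and $0<t\le1$. We cut $u_j$ along a suitable sphere of radius between $R$ and $R+1$, at a cost of at most $C|\{u_j\ne0\}\cap B_{R+1}\setminus B_R|$, and apply \eqref{scaling} to the outer part. Letting $j\to\infty$ and then $R\to\infty$, we get
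$$I(V)\ge\FF(u)+(1-t)^{2/3}I(V)\ge\big(t^{2/3}+(1-t)^{2/3}\big)I(V).$$
Hence $t=1$ and $u$ is a solution.
\end{proof}

From now on $u$ is a $\Lambda$-minimizer. \emph{All balls in which $u$ is examined have radius $r\le\min\{r_0,\Lambda^{-2}\}$}, where $r_0$ is small and depends only on $M,W,\varphi$. In particular $\Lambda r\le\sqrt r$. In compactness arguments both $u$ and $\Lambda$ may change along the sequence.

\subsection{Pairs of sets}

A \emph{pair} is a couple $(E_1,E_2)$ of disjoint, possibly empty, sets of locally finite perimeter. We set $\Phi(E;A)=\int_{\dd^*E\cap A}\Phi(\nu_E)\,d\HH^2$.

\begin{definition}
The \emph{deviation} $\dev(x,r)$ of a pair is the least $\kappa\ge0$ for which there are $\Phi_1,\Phi_2\in\CA$ such that
$$\sum_i\Phi_i(E_i;B_r(x))\le\sum_i\Phi_i(E_i';B_r(x))+\kappa r^2$$
for all pairs $(E_1',E_2')$ with $E_i'\Delta E_i\subset\subset B_r(x)$. Let $\CP$ be the family consisting of $\emptyset$, $\R^3$ and all open half-spaces. We set
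\begin{align*}
\theta_i(x,r)&=r^{-3}\min\{|E_i\cap B_r(x)|,|B_r(x)\setminus E_i|\},\\
\fl(x,r)&=r^{-3}\max_i\min_{H\in\CP}|(E_i\Delta H)\cap B_r(x)| .
\end{align*}
\end{definition}

The integrands $\Phi_i$ may depend on the ball. Note that $\dev(y,\rho)\le(r/\rho)^2\dev(x,r)$ if $B_\rho(y)\subset B_r(x)$.

\begin{lemma}\label{density}
For every pair,
\begin{equation}\label{smallper}
P(E_i;B_{r/2}(x))\le C\big(\theta_i(x,r)+\dev(x,r)\big)r^2 .
\end{equation}
Moreover there is $c_0>0$ with the following property. If $\theta_i(x,r)\le c_0$ and $\dev(y,\rho)\le c_0(\rho/r)^{1/8}$ for all $B_\rho(y)\subset B_r(x)$, then $P(E_i;B_{r/2}(x))=0$.
\end{lemma}

\begin{proof}
Let $i=1$ and $x=0$. If the minimum defining $\theta_1$ is attained by $E_1$, choose $s\in(r/2,r)$ with $\HH^2(E_1\cap\dd B_s)\le2\theta_1r^2$ and compare with $(E_1\setminus B_s,E_2)$. Otherwise choose $s$ with $\HH^2(\dd B_s\setminus E_1)\le2\theta_1r^2$ and compare with $(E_1\cup B_s,E_2\setminus B_s)$, observing that $E_2\cap\dd B_s\subset\dd B_s\setminus E_1$. This proves \eqref{smallper}.

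By the relative isoperimetric inequality it follows that
$$\theta_1(y,\rho/2)\le C\big(\theta_1(y,\rho)+\dev(y,\rho)\big)^{3/2}.$$
If $c_0$ is small, induction gives $\theta_1(y,2^{-k-1}r)\le8c_02^{-k/8}$ for all $y\in B_{r/2}$ and $k\ge0$. So $E_1$ has no point of density $\frac12$ in $B_{r/2}$.
\end{proof}

\section{Energy density estimates}

All the results of this section come from removing a part of the drop. Competitors of this kind are also used for Robin problems, see \cite{BG,CK}.

\begin{lemma}\label{removal}
If $D\subset\{u\ne0\}\cap B_r(x)$ has finite perimeter, then
\begin{equation}\label{cut}
\int_D|\D u|^2\,dx+\HH^2(J_u\cap D^{(1)})+P(D)\le C\,\HH^2(\dd^*D\setminus J_u).
\end{equation}
In particular
\begin{equation}\label{upper}
\int_{B_r(x)}|\D u|^2\,dx+\HH^2(J_u\cap B_r(x))\le Cr^2 .
\end{equation}
\end{lemma}

\begin{proof}
Compare $u$ with $u\one_{\R^3\setminus D}$. The bulk energy in $D$ disappears. At $\HH^2$-a.e. point of $J_u\cap(D^{(1)}\cup\dd^*D)$ at least one nonzero trace is replaced by zero, and the other trace is either unchanged or also replaced by zero. So the surface density drops there by at least $L^{-1}$. New jumps appear only on $\dd^*D\setminus J_u$. Finally $\Lambda|D|\le C\sqrt r\,P(D)$ can be absorbed in the left-hand side. For \eqref{upper} take $D=\{u\ne0\}\cap B_r(x)$, for which $\dd^*D\setminus J_u\subset\dd B_r(x)$.
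\end{proof}

We call a bounded $SBV$ function $w$, defined in a ball, \emph{subordinate to $u$} if $w=0$ a.e. on $\{u=0\}$ and $J_w\subset J_u$. For scalar $w$ of this kind, Borel sets $A$ and $0\le k<k'$, the coarea formula gives
\begin{equation}\label{coarea}
\int_k^{k'}\HH^2\big(A\cap\dd^*\{w>t\}\setminus J_u\big)\,dt\le\int_{A\cap\{w>k\}}|\D w|\,dx .
\end{equation}

\begin{lemma}[Sobolev inequality]\label{sobolev}
If $w$ is subordinate to $u$ and has compact support in $B_r(x)$, then $\|w\|_{L^6}\le C\|\D w\|_{L^2}$.
\end{lemma}

\begin{proof}
By \eqref{cut} and the isoperimetric inequality,
$$|\{|w|>t\}|^{2/3}\le C\HH^2(\dd^*\{|w|>t\}\setminus J_u).$$
Integrating in $t$ and using \eqref{coarea} we get $\|w\|_{3/2}\le C\|\D w\|_1$. Now apply this to $|w|^4$ and use H\"older's inequality.
\end{proof}

\begin{lemma}\label{sup}
For every $k\in(0,1]$ there is $\e(k)>0$ with the following property. Let $w\ge0$ be subordinate to $u$ in $B_r(x)$, with $|\D w|\le|\D u|$. If $|\{w>k\sqrt r\}|\le\e(k)r^3$, then $w\le2k\sqrt r$ a.e. in $B_{r/2}(x)$.
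\end{lemma}

\begin{proof}
We use De Giorgi's iteration. Let $x=0$ and, for $h\ge0$,
\begin{gather*}
k_h=(2-2^{-h})k\sqrt r,\qquad s_h=(1+2^{-h})\frac r2,\qquad A_h=\{w>k_h\}\cap B_{s_h},\\
m_h=r^{-3}|A_h|,\qquad e_h=r^{-2}\int_{A_h}|\D u|^2\,dx .
\end{gather*}
Apply \eqref{cut} to $D=\{w>t\}\cap B_s$ and average over $t\in(k_h,k_{h+1})$ and $s\in(s_{h+1},s_h)$. By \eqref{coarea} and the isoperimetric inequality,
$$X_{h+1}:=e_{h+1}+m_{h+1}^{2/3}\le C_k2^h\big((e_hm_h)^{1/2}+m_h\big).$$
Since $e_0\le C$ by \eqref{upper}, we have $X_1\le C_k\e(k)^{1/2}$. Moreover $X_{h+1}\le C_k2^hX_h^{5/4}$ as long as $X_h\le1$. Hence $X_h\to0$ if $\e(k)$ is small.
\end{proof}

\begin{corollary}\label{range}
The map $u$ has compact support. The nonzero essential values of $u$ in $B_{r/2}(x)$ lie in at most $C$ balls of radius $4\sqrt r$ centered on $M$.
\end{corollary}

\begin{proof}
Lemma \ref{sup} with $k=1$ and $w=3\sqrt r\,\one_{\{u\ne0\}}$ shows that $|\{u\ne0\}\cap B_r(x)|>\e(1)r^3$, unless $u=0$ in $B_{r/2}(x)$. As $\{u\neq0\}$ has finite measure, the first claim follows.

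If $b\in M$ is an essential value of $u$ in $B_{r/2}(x)$, the same lemma with $w=(3\sqrt r-|u-b|)_+\one_{\{u\ne0\}}$ gives $|\{|u-b|<2\sqrt r\}\cap B_r(x)|>\e(1)r^3$. Therefore a $4\sqrt r$-separated family of such values has at most $C$ elements.
\end{proof}

\section{Decay of the bulk energy}

A \emph{phase} of $u$ in a ball $B$ is a set of finite perimeter $E\subset\{u\ne0\}\cap B$ such that $\dd^*E\cap B\subset J_u$. In this case $(u-b)\one_E$ is subordinate to $u$ for every constant $b$. We first show that the coefficients can be frozen on a phase where $u$ has small oscillation.

\begin{lemma}\label{frozen}
Let $E$ be a phase in $B_r(x)$ with $|u-b|\le T\sqrt r$ on $E$, where $b\in M$. Let $\psi\in C_c^\infty(B_r(x);\R^N)$ satisfy $|\psi|+r|\D\psi|\le T\sqrt r$. If $r$ is small in terms of $T$, then
$$\int_EW(b,\D u)\,dx\le\int_EW(b,\D u+\D\psi)\,dx+C_Tr^{5/2}.$$
\end{lemma}

\begin{proof}
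Let $v=\Pi(u+\psi)$ on $E$ and $v=u$ elsewhere. Then $J_v\subset J_u$, zero traces are unchanged, and the other traces move by at most $C_T\sqrt r$. By \eqref{upper} the surface energy increases by at most $C_Tr^{5/2}$. On $E$ we have $|D\Pi(u+\psi)-\Pi_b|\le C_T\sqrt r$. Hence, by \eqref{Wproj},
$$W(v,\D v)\le W(b,\D u+\D\psi)+C_T\sqrt r\,|\D u+\D\psi|^2 .$$
Also $W(u,\D u)\ge W(b,\D u)-C_T\sqrt r\,|\D u|^2$. We conclude by $\Lambda$-minimality and \eqref{upper}.
\end{proof}

A \emph{splitting} of $u$ in $B$ is a pair of phases $(E_1,E_2)$ whose union is $\{u\ne0\}\cap B$. Given a splitting, we denote by $J'=J_u\setminus(\dd^*E_1\cup\dd^*E_2)$ the set of jumps inside the phases. For $B_r(x)\subset B$ we define
$$\omega(x,r)=\frac1{r^4}\sum_{i}\min_{b\in M}\int_{E_i\cap B_r(x)}|u-b|^2\,dy,\qquad Y(x,r)=\omega(x,r)+r^{1/4}.$$
Clearly $\omega(y,\rho)\le(r/\rho)^4\omega(x,r)$ if $B_\rho(y)\subset B_r(x)$.

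\begin{lemma}[Caccioppoli inequality]\label{caccioppoli}
Assume $\omega(x,r)\le\e(1)$, and let $b_1,b_2$ attain the minima in its definition. Then $|u-b_i|\le2\sqrt r$ on $E_i\cap B_{r/2}(x)$ and
$$\frac1{r^2}\int_{B_{r/4}(x)}|\D u|^2\,dy+\frac{\HH^2(J'\cap B_{r/4}(x))}{r^2}+\dev(x,r/4)\le C\big(\omega(x,r)+\sqrt r\big).$$
\end{lemma}

\begin{proof}
The first claim follows from Chebyshev's inequality and Lemma \ref{sup} with $w=|u-b_i|\one_{E_i}$.

Let $x=0$, $\Phi_i=\varphi(b_i,\cdot)$ and $r/4\le s<t\le r/2$. Let $(E_1',E_2')$ be a pair with $E_i'\Delta E_i\subset\subset B_s$. Take a cut-off function $\zeta$ equal to $0$ near $\overline B_s$ and to $1$ near $\dd B_t$, with $0\le\zeta\le1$ and $|\D\zeta|\le2/(t-s)$. Define $v=\Pi(b_i+\zeta(u-b_i))$ on $E_i'\cap B_t$, $v=0$ on the rest of $B_t$, and $v=u$ outside $B_t$.

In $B_s$ the energy of $v$ is at most $\sum_i\Phi_i(E_i';B_s)$, while by \eqref{Hphi} and \eqref{upper} the surface energy of $u$ is at least
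$$\sum_i\Phi_i(E_i;B_s)+L^{-1}\HH^2(J'\cap B_s)-Cr^{5/2}.$$
In $B_t\setminus B_s$ we have $J_v\subset J_u$, and the surface energy increases by at most $Cr^{5/2}$ as in Lemma \ref{frozen}. Therefore
\begin{multline}\label{comparison}
c\int_{B_s}|\D u|^2\,dy+c\,\HH^2(J'\cap B_s)+\sum_i\Phi_i(E_i;B_s)\\
\le\sum_i\Phi_i(E_i';B_s)+C\int_{B_t\setminus B_s}|\D u|^2\,dy+\frac{Cr^4\omega(0,r)}{(t-s)^2}+Cr^{5/2}.
\end{multline}
Take first $E_i'=E_i$. Hole filling and the standard iteration lemma \cite[Lemma 6.1]{Giu} give $\int_{B_{r/3}}|\D u|^2\le C(\omega(0,r)+\sqrt r)r^2$. The remaining estimates follow from \eqref{comparison} with $s=r/4$ and $t=r/3$.
\end{proof}

The next lemma is the main estimate of this section.

\begin{lemma}\label{decay}
There exist $\tau\in(0,\frac1{40})$ and $\delta_1>0$ such that, for every splitting,
$$Y(x,r)+\fl(x,r)\le\delta_1\quad\Longrightarrow\quad Y(x,\tau r)\le\tau^{1/8}\,Y(x,r).$$
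\end{lemma}

\begin{proof}
Consider a sequence of minimizers $u_j$, splittings and balls such that $Y_j=Y(x_j,r_j)\to0$ and $\fl(x_j,r_j)\to0$. We shall prove that, along a subsequence,
\begin{equation}\label{goal}
\limsup_j\,\omega(x_j,\tau r_j)/Y_j\le C_1\tau
\end{equation}
with $C_1$ independent of $\tau$. The lemma then follows by contradiction, once $\tau$ is chosen so that $C_1\tau+\tau^{1/4}<\tau^{1/8}$.

We treat each of the two phases separately. Let $E^j\subset B_1$ be the rescaled phase and $b_j$ the corresponding optimal constant. We may assume that $E^j\to H\in\CP$ in $L^1(B_1)$ and $b_j\to b$. Set
$$v_j(y)=\frac{u_j(x_j+r_jy)-b_j}{\sqrt{r_jY_j}}\,\one_{E^j}(y).$$
Then $\|v_j\|_{L^2(B_1)}\le1$, and $\|\D v_j\|_{L^2(B_{1/4})}\le C$ by Lemma \ref{caccioppoli}. By Lemma \ref{sobolev}, applied after multiplication by a cut-off function, $v_j$ is bounded in $L^6(B_{1/5})$.

The jump set of $v_j$ is contained in the union of $\dd^*E^j$ and the rescaled set $J'$. By Lemma \ref{caccioppoli} and \eqref{smallper}, its area tends to zero on compact subsets of $H\cap B_{1/4}$. We apply Ambrosio's theorem there to the truncations of $v_j$. The $L^6$ bound allows us to remove the truncation and excludes concentration near $\dd H$ and outside $H$. We obtain $v\in H^1(H\cap B_{1/5})$ such that, along a subsequence,
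$$v_j\to v\one_H\ \text{ strongly in }L^2(B_{1/5}),\qquad\D v_j\rightharpoonup\one_H\D v\ \text{ weakly in }L^2(B_{1/5}).$$

Let $\psi\in C^\infty_c(B_{1/5};\R^N)$. Lemma \ref{frozen}, applied in $B_{r_j/2}(x_j)$ with the test function $\sqrt{r_jY_j}\,\psi((\cdot-x_j)/r_j)$, gives
$$\int_{E^j\cap B_{1/5}}\big[W(b_j,\D v_j+\D\psi)-W(b_j,\D v_j)\big]\,dy\ge-C_\psi\frac{\sqrt{r_j}}{Y_j}\ge-C_\psi r_j^{1/4}.$$
The integrand is affine in $\D v_j$, so we can pass to the limit. Since $\psi$ is arbitrary, $v$ is a weak solution in $H\cap B_{1/5}$ of the constant coefficient elliptic system associated with $W(b,\cdot)$, with the natural boundary condition on $\dd H$.

For this flat problem we have the classical estimate
$$\sup_{H\cap B_{1/40}}|\D v|\le C\|\D v\|_{L^2(H\cap B_{1/5})}\le C,$$
uniformly in $H$. (Tangential derivatives solve the same problem, and the system determines the remaining derivatives.) So there is a constant vector $v_0$ such that
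$$\lim_j\int_{E^j\cap B_\tau}|v_j-v_0|^2\,dy=\int_{H\cap B_\tau}|v-v_0|^2\,dy\le C\tau^5 .$$
Replacing $b_j+\sqrt{r_jY_j}\,v_0$ by a nearest point of $M$ at most doubles its distance from the values of $u_j$ on the phase. This proves \eqref{goal}.
\end{proof}

\section{Excess improvement for two sheets}

This section concerns pairs of sets only. For a single set the following theorem is classical, see \cite{Bo,DS}.

\begin{theorem}\label{sheets}
There exist $\alpha,\delta_2>0$ with the following property. Let $(E_1,E_2)$ be a pair in $B_1$ and let $\delta\le\delta_2$. Assume that $\dev(y,\rho)\le\delta\rho^{1/8}$ for all $B_\rho(y)\subset B_1$, that
$$|(E_1\Delta\{x_3<0\})\cap B_1|\le\delta,$$
and that either $E_2=\emptyset$ or $|(E_2\Delta\{x_3>0\})\cap B_1|\le\delta$. Then in $D_{1/4}\times(-\frac12,\frac12)$ we have $E_1=\{x_3<f_1\}$ and, in the second case, $E_2=\{x_3>f_2\}$, where $f_1\le f_2$, $|f_i|\le\frac1{100}$ and $\|\D f_i\|_{C^{0,\alpha}}\le1$.
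\end{theorem}

\subsection{The linearized problem}

The blow-up leads to a two membranes problem for two different operators, for which see \cite{CDS,CDV}. Since the sheets are two-dimensional, the regularity we need follows from Morrey's argument for planar elliptic equations \cite{Mo}.

\begin{lemma}\label{membranes}
Let $Q_1,Q_2$ be quadratic forms on $\R^2$ with $c|\xi|^2\le Q_i(\xi)\le C|\xi|^2$. Let $(v_1,v_2)\in H^1(D_{1/2};\R^2)$ minimize $\sum_i\int Q_i(\D v_i)$ with respect to compactly supported perturbations, either freely or under the constraint $v_1\le v_2+d$, with $d$ affine. Then
$$\|\D v_i\|_{C^{0,\beta}(D_{1/8})}\le C\|\D v_i\|_{L^2(D_{1/2})},$$
where $\beta>0$ and $C$ depend only on the ellipticity constants.
\end{lemma}

\begin{proof}
We only need to treat the constrained case. Let $\zeta$ be a cut-off function and $\Delta_h$ a difference quotient. For small $t>0$ the value of $v_i+t\Delta_{-h}(\zeta^2\Delta_hv_i)$ at a point is a convex combination of three values of $v_i$, with coefficients independent of $i$. Applying this variation to $v_1$ and $v_2+d$ preserves the constraint, and the usual computation gives $v_i\in H^2_{loc}$. In particular $v_i$ is continuous.

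Let $A_i$ be the matrix of $Q_i$. On the open set $\{v_1<v_2+d\}$ we have $A_i:D^2v_i=0$. Varying both functions by the same amount gives $\sum_iA_i:D^2v_i=0$ a.e. On the contact set $D^2v_1=D^2v_2$ a.e., so that $(A_1+A_2):D^2v_i=0$ a.e. on it. Thus each $v_i$ solves a uniformly elliptic equation in nondivergence form. In the plane this implies $|D^2v_i|^2\le-C\det D^2v_i$ a.e.

Multiplying by $\zeta^2$ and integrating the determinant by parts, we find for every $p\in\R^2$ and $D_{2\rho}(y)\subset\subset D_{1/2}$
$$\int_{D_\rho(y)}|D^2v_i|^2\le\frac C{\rho^2}\int_{D_{2\rho}(y)\setminus D_\rho(y)}|\D v_i-p|^2 .$$
By Poincar\'e's inequality on the annulus and hole filling, $\int_{D_\rho(y)}|D^2v_i|^2\le C\rho^{2\beta}\|\D v_i\|_2^2$ for $y\in D_{1/4}$ and $\rho\le\frac1{10}$. Morrey's Dirichlet growth theorem concludes the proof.
\end{proof}

\subsection{Excess and height bound}

Let $(E_1,E_2)$ be as in Theorem \ref{sheets}, with $\delta$ small. We write the proof for two sets. If $E_2=\emptyset$, the index $2$ and the constraint are simply dropped. Set $F_1=E_1$ and $F_2=B_1\setminus E_2$, so that $F_1\subset F_2$, and let $\nu$ denote their outer normals. For $A\subset D_{1/2}$ let $\cyl(A)=A\times(-\frac12,\frac12)$.

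By Lemma \ref{density},
\begin{equation}\label{dens}
\theta_i(y,\rho)\ge c_0\qquad\text{if }y\in\dd F_i\text{ and }B_\rho(y)\subset B_1.
\end{equation}
Hence $\{x_3<-\frac1{100}\}\subset F_i\subset\{x_3<\frac1{100}\}$ in $\cyl(D_{1/2})$. We define the vertical rearrangements
$$f_i(x')=-\frac12+\int_{-1/2}^{1/2}\one_{F_i}(x',t)\,dt .$$
These are $BV$ functions with $f_1\le f_2$ and $|f_i|\le\frac1{100}$. By the divergence theorem, for Borel sets $A\subset D_{1/2}$,
\begin{equation}\label{push}
\int_{\dd^*F_i\cap\cyl(A)}\nu\,d\HH^2=\big(-Df_i(A),|A|\big).
\end{equation}
Consequently, for every convex one-homogeneous $\Psi\ge0$,
\begin{equation}\label{jensen}
\int_A\Psi(-Df_i,1)\le\int_{\dd^*F_i\cap\cyl(A)}\Psi(\nu)\,d\HH^2 .
\end{equation}
Here and below, convex functions of measures are understood in the usual sense, with the recession function acting on the singular part.

For $p\in\R^2$ let $\nu_p=(-p,1)/\sqrt{1+|p|^2}$. For $\mathbf p=(p_1,p_2)$ we define the \emph{excess}
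$$\ex(x',r,\mathbf p)=\frac1{r^2}\sum_i\int_{\dd^*F_i\cap\cyl(D_r(x'))}(1-\nu\cdot\nu_{p_i})\,d\HH^2 .$$
Let $Z_i$ be the set of points $x'$ over which the vertical section of $F_i$ is not equivalent to $(-\frac12,f_i(x'))$. Almost every such vertical line meets $\dd^*F_i$ at a point where $\nu_3<0$.

Assume $|p_i|\le\frac12$ and $\ex=\ex(x',r,\mathbf p)\le1$. Then $1-\nu\cdot\nu_{p_i}\ge\frac12$ where $\nu_3<0$. Using this, and \eqref{jensen} with $\Psi(\nu)=|\nu|-\nu\cdot\nu_{p_i}$, we get
\begin{equation}\label{bad}
|Z_i\cap D_r(x')|\le2\ex r^2,\qquad|Df_i-p_i|(D_r(x'))\le C\sqrt\ex\,r^2 .
\end{equation}

Let $\ell_i$ be the affine function with slope $p_i$ and the same mean as $f_i$ on $D_r(x')$. By Poincar\'e's inequality, $\|f_i-\ell_i\|_{L^1(D_r(x'))}\le C\sqrt\ex\,r^3$. Suppose that a point $y\in\dd F_i$ over $D_{3r/4}(x')$ has distance at least $hr$ from the graph of $\ell_i$, with $h\le\frac14$. In $B_{hr}(y)$ the set $F_i$ differs from $\{x_3<\ell_i\}$ by a set of measure at most $C\sqrt\ex\,r^3$, so \eqref{dens} gives $c_0h^3\le C\sqrt\ex$. For small $\ex$ we obtain the \emph{height bound}
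\begin{equation}\label{height}
F_i\Delta\{x_3<\ell_i\}\subset\{|x_3-\ell_i|\le C\ex^{1/6}r\}\qquad\text{in }\cyl(D_{3r/4}(x')).
\end{equation}

\subsection{Decay of the excess}

The proof of the next lemma is a blow-up argument of the kind used in \cite{Ev}, applied to convex functionals on $BV$ as in \cite{AG}.

\begin{lemma}[Excess improvement]\label{improvement}
There exist $\sigma\in(0,\frac18)$ and $\e_1>0$ with the following property. Let $x'\in D_{1/4}$, $r\le\frac1{100}$, $|p_i|\le\frac12$ and $\ex=\ex(x',r,\mathbf p)$. If $\ex\le\e_1$ and $\delta r^{1/8}\le\e_1\ex$, then there is $\mathbf q$ such that
$$|\mathbf q-\mathbf p|\le C\sqrt\ex,\qquad\ex(x',\sigma r,\mathbf q)\le\sigma^\beta\ex .$$
\end{lemma}

\begin{proof}
Suppose that the conclusion fails along a sequence with $\ex=\ex_j\to0$ and $\delta_jr_j^{1/8}=o(\ex)$. We rescale so that $x'=0$ and $r=1$, and omit the index $j$ when this causes no confusion.

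\textbf{Step 1.} \emph{Comparison with graphs.} By \eqref{bad} we can choose a generic $s\in(\frac58,\frac34)$ with $\HH^1(Z_i\cap\dd D_s)\le C\ex$. Let $t<\frac12$, and let $g_1\le g_2$ be $BV$ functions with $g_i=f_i$ outside a compact subset of $D_t$ and $|g_i-\ell_i|\le1$ in $D_{3/4}$. Over $D_s$ we replace $F_i$ by $\{x_3<g_i\}$. The new sets are still ordered. By \eqref{height}, the area created over $\dd D_s$ is at most $C\ex^{1/6}\ex=o(\ex)$.

The change of $F_i$ takes place in $B_2(z_i)$, where $z_i=(0,\ell_i(0))$. If $|z_1-z_2|\le10$, we use the bound on $\dev(z_1,12)$. Otherwise the two changes are admissible one at a time, and we add the inequalities given by $\dev(z_1,2)$ and $\dev(z_2,2)$. In both cases there are $\Phi_1,\Phi_2\in\CA$, depending on $j$ but not on $g_i$, such that
$$\sum_i\Phi_i(F_i;\cyl(D_s))\le\sum_i\int_{D_s}\Phi_i(-Dg_i,1)+o(\ex).$$
Set $\Psi_i(\nu)=\Phi_i(\nu)-D\Phi_i(\nu_{p_i})\cdot\nu$. Since $Dg_i(D_s)=Df_i(D_s)$, by \eqref{push} we may replace $\Phi_i$ with $\Psi_i$ in this inequality. Define the measures
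$$\mu_j(A)=\frac1\ex\sum_i\int_{\dd^*F_i\cap\cyl(A)}\Psi_i(\nu)\,d\HH^2 .$$
By \eqref{ell}, $\mu_j(D_1)\le C$. Using \eqref{jensen} on $D_s\setminus D_t$ we arrive at
\begin{equation}\label{graphmin}
\mu_j(D_t)\le\frac1\ex\sum_i\int_{D_t}\Psi_i(-Dg_i,1)+o(1).
\end{equation}

\textbf{Step 2.} \emph{Compactness.} Let
$$v_i^j=\frac{f_i-\ell_i}{\sqrt\ex},\qquad G_i^j(\xi)=\frac{\Psi_i(-p_i-\sqrt\ex\,\xi,1)}{\ex},\qquad\Gamma_j(a)=\frac{\sqrt{1+\ex a^2}-1}{\ex}.$$
The convex functions $G_i^j(\xi)$ and $\Gamma_j(|\xi|)$ are both comparable to $\min\{|\xi|^2,|\xi|/\sqrt\ex\}$. Along a subsequence $\mu_j\rightharpoonup\mu$ in $D_1$, and $G_i^j\to Q_i$ in $C^1_{loc}$, where $Q_i$ is a uniformly elliptic quadratic form. By \eqref{jensen},
\begin{equation}\label{Gmu}
\sum_iG_i^j(Dv_i^j)\le\mu_j .
\end{equation}
Thus $Dv_i^j$ is the sum of a function bounded in $L^2$ and a measure of mass $O(\sqrt\ex)$. We may assume that $v_i^j\to v_i$ in $L^1(D_1)$, with $\|v_i\|_{H^1(D_1)}\le C$. Bounding $G_i^j$ from below by its tangent planes at a continuous field that approximates $\D v_i$ in $L^2$, we deduce from \eqref{Gmu} that
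\begin{equation}\label{lsc}
\mu\ge\sum_iQ_i(\D v_i)\,dx' .
\end{equation}

Let $\rho_\e$ be a radial mollifier. By Jensen's inequality and the convexity of $\Gamma_j$,
$$\int_{D_{1/2}}\Gamma_j(|v_i^j-\rho_\e*v_i^j|)\le\int_{D_1}\Gamma_j(\e|Dv_i^j|)\le C\e .$$
Moreover $\rho_\e*v_i^j\to\rho_\e*v_i$ uniformly on $D_{1/2}$, $\Gamma_j(a)\le a^2$ and $\Gamma_j(2a)\le4\Gamma_j(a)$. Hence
\begin{equation}\label{strong}
\int_{D_{1/2}}\Gamma_j(|v_i^j-v_i|)\,dx'\to0 .
\end{equation}

The ordering of the sheets reads $v_1^j\le v_2^j+d_j$, with $d_j=(\ell_2-\ell_1)/\sqrt\ex$. So the negative parts of the affine functions $d_j$ are bounded in $L^1(D_1)$. Along a subsequence, either $d_j$ converges to an affine function $d$, or $d_j\to+\infty$ uniformly on $D_{1/2}$. In the first case $v_1\le v_2+d$, and we call this the limit constraint. In the second case there is no limit constraint.

\textbf{Step 3.} \emph{Minimality of the limit.} Let $t'<t<\frac12$ with $\mu(\dd D_t)=0$. Let $(w_1,w_2)\in H^1$ satisfy the limit constraint and coincide with $(v_1,v_2)$ outside $D_{t'}$. Set $w_i^\e=\rho_\e*w_i$, and in the first case add to $w_2^\e$ the infinitesimal constant $\|d_j-d\|_{L^\infty(D_1)}$. In both cases $w_1^\e\le w_2^\e+d_j$ in $D_{1/2}$ for large $j$. Take $\zeta\in C_c^\infty(D_t;[0,1])$ with $\zeta=1$ on $D_{t'}$. For large $j$ the functions
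$$g_i=\ell_i+\sqrt\ex\,\big(\zeta w_i^\e+(1-\zeta)v_i^j\big)$$
are admissible in \eqref{graphmin}. On $D_t\setminus D_{t'}$ the corresponding energy is at most
$$C\sum_i\Big(\Gamma_j(|Dv_i^j|)+|\D w_i^\e|^2+\Gamma_j(|\D\zeta||w_i^\e-v_i^j|)\Big).$$
We let $j\to\infty$ and then $\e\to0$. By \eqref{Gmu} and \eqref{strong},
$$\mu(D_t)\le\sum_i\int_{D_{t'}}Q_i(\D w_i)+C\mu(D_t\setminus D_{t'})+C\sum_i\int_{D_t\setminus D_{t'}}|\D v_i|^2 .$$
Letting $t'\uparrow t$ we get $\mu(D_t)\le\sum_i\int_{D_t}Q_i(\D w_i)$. Together with \eqref{lsc}, this shows that $\mu=\sum_iQ_i(\D v_i)\,dx'$ in $D_{1/2}$ and that Lemma \ref{membranes} applies to $(v_1,v_2)$.

\textbf{Step 4.} \emph{Conclusion.} Let $\xi_i=\D v_i(0)$ and $q_i=p_i+\sqrt\ex\,\xi_i$, so that $|\mathbf q-\mathbf p|\le C\sqrt\ex$. Set $\widetilde\Psi_i(\nu)=\Phi_i(\nu)-D\Phi_i(\nu_{q_i})\cdot\nu$. The difference $\widetilde\Psi_i-\Psi_i$ is linear, so its integral can be computed with \eqref{push}. This gives
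\begin{align*}
\frac1\ex\sum_i\int_{\dd^*F_i\cap\cyl(D_\sigma)}\widetilde\Psi_i(\nu)\,d\HH^2
&=\mu_j(D_\sigma)-\sum_i\int_{D_\sigma}\big[G_i^j(\xi_i)+DG_i^j(\xi_i)\cdot(Dv_i^j-\xi_i)\big]\\
&\longrightarrow\ \sum_i\int_{D_\sigma}Q_i(\D v_i-\xi_i)\le C\sigma^{2+2\beta}.
\end{align*}
By \eqref{ell}, $\ex(0,\sigma,\mathbf q)\le(C\sigma^{2\beta}+o(1))\ex$. This is a contradiction if $C\sigma^{2\beta}<\sigma^\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheets}]
Choose $s\in(\frac34,1)$ such that the traces of $F_i$ and of $\{x_3<0\}$ on $\dd B_s$ differ by an area at most $C\delta$. Replacing both $F_i$ by $\{x_3<0\}$ in $B_s$ gives $\sum_i\Phi_i(F_i;B_s)\le\pi s^2\sum_i\Phi_i(e_3)+C\delta$. Moreover $\int_{\dd^*F_i\cap B_s}\nu\,d\HH^2=\pi s^2e_3+O(\delta)$. By \eqref{ell} we conclude that $\ex(x',\frac1{100},0)\le C\delta$ for all $x'\in D_{1/4}$.

Let $r_k=\sigma^k/100$. Starting from $\mathbf p^0=0$, we define $\mathbf p^{k+1}$ by Lemma \ref{improvement} if $\delta r_k^{1/8}\le\e_1\ex_k$, where $\ex_k=\ex(x',r_k,\mathbf p^k)$. Otherwise we set $\mathbf p^{k+1}=\mathbf p^k$ and use $\ex_{k+1}\le\sigma^{-2}\ex_k$. In both cases
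$$\ex_{k+1}\le\sigma^\beta\ex_k+C\delta r_k^{1/8},\qquad|\mathbf p^{k+1}-\mathbf p^k|\le C\sqrt{\ex_k}.$$
Fix $\alpha>0$ with $2\alpha<\min\{\beta,\frac18\}$. If $\delta_2$ is small, the iteration never stops, the slopes remain smaller than $\frac12$, and $\ex_k\le C\delta r_k^{2\alpha}$. By \eqref{bad} and Campanato's criterion, $f_i\in C^{1,\alpha}(D_{1/4})$ with $\|\D f_i\|_{C^{0,\alpha}}\le C\sqrt\delta$. Again by \eqref{bad}, $Z_i$ has density zero at every point of $D_{1/4}$, so it is negligible there. Thus $F_i$ is the subgraph of $f_i$.
\end{proof}

\begin{corollary}\label{liouville}
There is $\delta_3>0$ with the following property. If a pair in $\R^3$ has zero deviation in every ball and $\fl(0,R)\le\delta_3$ for all $R\ge2$, then $E_1,E_2\in\CP$.
\end{corollary}

\begin{proof}
We may assume $\dd E_1\ne\emptyset$. Let $s=\delta_3^{1/4}$, and let $H_i\in\CP$ be optimal for $\fl(0,R)$. If $\dd E_i\neq\emptyset$, Lemma \ref{density} gives $\theta_i(0,sR)\ge c_0/8$ for large $R$. Then $\dd H_i$ meets $B_{sR}$, since otherwise $\theta_i(0,sR)\le\delta_3s^{-3}=s$. So, with an error $CsR^3$, we can assume that $\dd H_i$ passes through the origin.

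If $\dd E_2=\emptyset$, then $E_2=\emptyset$. Otherwise the disjointness of $E_1$ and $E_2$ shows that $H_2$ differs from the complement of $H_1$ in $B_R$ by a measure at most $CsR^3$. For $\delta_3$ small, Theorem \ref{sheets} applies in $B_R$ after a rotation and a dilation. Hence the normal to $\dd E_i$ oscillates by at most $C(\rho/R)^\alpha$ in $B_\rho$. Letting $R\to\infty$ we find that it is constant, and so $E_i\in\CP$.
\end{proof}

\section{An $\e$-regularity theorem}

A \emph{model} in $B_r(x)$ is a map $\bar u$ equal to $b_1$ on a half-space $H$ with $x\in\dd H$ and to $b_2$ on its complement, where $b_1,b_2\in M\cup\{0\}$ and either $b_1=b_2$ or $|b_1-b_2|\ge10\sqrt r$.

\begin{theorem}\label{epsreg}
There is $\e_0\in(0,1)$ with the following property. Assume that $r\le\e_0$ and that, for some model $\bar u$,
$$\big|\{|u-\bar u|>\e_0\sqrt r\}\cap B_r(x)\big|\le\e_0r^3 .$$
If $b_1=b_2$, then $K\cap B_{r/64}(x)=\emptyset$. If $b_1\ne b_2$, then $\Sigma\cap B_{r/64}(x)=\emptyset$ and $\HH^2(J_u\cap B_{r/128}(x))\ge cr^2$.
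\end{theorem}

\begin{proof}
We consider a sequence satisfying the hypotheses with $\e_j\to0$ in place of $\e_0$, and show that the conclusion holds for large $j$ along a subsequence. We omit the index $j$ and take $x=0$. Up to exchanging $b_1$ and $b_2$, one of four cases occurs: $b_1=b_2=0$; $b_1=b_2\in M$; $b_1\in M$ and $b_2=0$; or $b_1\ne b_2$ and both lie in $M$. Accordingly, let $(H_1,H_2)$ be
$$(\emptyset,\emptyset),\qquad(\R^3,\emptyset),\qquad(H,\emptyset),\qquad(H,\R^3\setminus\overline H).$$

\textbf{Step 1.} \emph{Construction of a splitting.} Let $S=\{b_1,b_2\}\setminus\{0\}$ and
$$w=\min\{\dist(u,S),3\sqrt r\}\,\one_{\{u\ne0\}},$$
with $\dist(u,\emptyset)=\infty$. Lemma \ref{sup} applies for each fixed $k$ and large $j$, so $\|w\|_{L^\infty(B_{r/2})}=o(\sqrt r)$. Let $E_i=\{|u-b_i|<\sqrt r\}\cap B_{r/2}$ if $H_i\ne\emptyset$, and $E_i=\emptyset$ otherwise. The values of $u$ on $E_i$ and on $B_{r/2}\setminus E_i$ are at positive distance. Hence $\dd^*E_i\cap B_{r/2}\subset J_u$, and $(E_1,E_2)$ is a splitting in $B_{r/2}$. Moreover
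\begin{equation}\label{start}
Y(0,r/2)=o(1),\qquad|(E_i\Delta H_i)\cap B_{r/2}|=o(r^3).
\end{equation}

\textbf{Step 2.} \emph{Flatness holds at all scales.} Let $\delta=\min\{\delta_1/2,\delta_3\}$. By \eqref{start}, $Y(y,r/4)=o(1)$ uniformly for $y\in B_{r/4}$. If $\fl(y,\rho)\le\delta$ for all $\rho\in[\rho_*,r/4]$, iteration of Lemma \ref{decay} gives
\begin{equation}\label{Ydecay}
Y(y,\rho)\le o(1)\,(\rho/r)^{1/8}\qquad\text{for }\rho\in[\rho_*,r/4],
\end{equation}
uniformly in $y$ and $\rho_*$. We claim that, for large $j$, $\fl(y,\rho)\le\delta$ for all $y\in B_{r/4}$ and all $\rho\le r/4$.

If not, along a subsequence there are $y_j$ and $\rho_j$ such that $\fl(y_j,\rho_j)>\delta$ and $\fl(y_j,\rho)\le\delta$ for $2\rho_j\le\rho\le r/4$. By \eqref{start}, $\rho_j/r\to0$. By \eqref{Ydecay} and Lemma \ref{caccioppoli}, $\dev(y_j,R\rho_j)\to0$ for every fixed $R$. By \eqref{smallper}, the sets $(E_i-y_j)/\rho_j$ have locally bounded perimeters, so a subsequence converges in $L^1_{loc}$ to a pair in $\R^3$.

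This limit pair has zero deviation in every ball. To see this, glue a competitor to the approximating pairs along a sphere on which the traces converge. The glued sets are disjoint, and one concludes by the compactness of $\CA$ and the lower semicontinuity of anisotropic perimeters. The limit also satisfies $\fl(0,R)\le\delta$ for $R\ge2$ and $\fl(0,1)\ge\delta$. This contradicts Corollary \ref{liouville}, and the claim is proved.

\textbf{Step 3.} \emph{Conclusion.} By the claim, \eqref{Ydecay} holds at all scales. Lemma \ref{caccioppoli} then gives, for $y\in B_{r/4}$ and $\rho\le r/16$,
$$\dev(y,\rho)+\rho^{-2}\HH^2(J'\cap B_\rho(y))\le o(1)\,(\rho/r)^{1/8}.$$
The rectifiable set $J'$ has density zero at every point of $B_{r/4}$, so it is $\HH^2$-negligible there. Thus $J_u=\dd^*E_1\cup\dd^*E_2$ in $B_{r/4}$. If $b_1=b_2$, Lemma \ref{density} and \eqref{start} show that $P(E_i;B_{r/32})=0$. If $b_1\neq b_2$, Theorem \ref{sheets} applies in $B_{r/16}$ and gives the description of Definition \ref{regular} in a cylinder containing $B_{r/64}$. The lower bound on the area follows because the graph of $f_1$ lies within distance $r/1600$ of $\dd H$.
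\end{proof}

\section{Proof of the main theorem}

We first show that every ball centered on $K$ contains a regular piece of boundary of comparable size.

\begin{lemma}\label{porous}
There is $c_1>0$ with the following property. For all $x\in K$ and $r\le c_1$ there is a ball $B_\rho(y)\subset B_r(x)$ such that
$$\rho\ge c_1r,\qquad B_\rho(y)\cap\Sigma=\emptyset,\qquad\HH^2(J_u\cap B_{\rho/2}(y))\ge c_1r^2 .$$
\end{lemma}

\begin{proof}
Suppose that the statement with $c_1=1/j$ fails for $u_j$, $x=0\in K_j$ and $r_j\le1/j$.

\textbf{Step 1.} \emph{Blow-up.} We use Corollary \ref{range}, pass to a subsequence, and group together the centers whose mutual distances are $O(\sqrt{r_j})$. We find a constant $T$ and points $b_j^1,\dots,b_j^n\in M$ such that $|b_j^l-b_j^{l'}|/\sqrt{r_j}\to\infty$ for $l\ne l'$, and such that the sets
$$E_j^l=\{|u_j-b_j^l|\le T\sqrt{r_j}\}\cap B_{r_j/2}$$
cover $\{u_j\ne0\}\cap B_{r_j/2}$. For large $j$ these sets are disjoint phases. Define $U_j:B_{1/2}\to\R^n\times\R^N$ by
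$$U_j(z)=\Big(e_l,\frac{u_j(r_jz)-b_j^l}{\sqrt{r_j}}\Big)\ \text{ if }r_jz\in E_j^l,\qquad U_j(z)=0\ \text{ if }u_j(r_jz)=0 .$$
We call the first component the label. By \eqref{upper} and Ambrosio's theorem we may assume that $U_j\to U$ in $L^1$ and $\D U_j\rightharpoonup\D U$ in $L^2$, where $U\in SBV(B_{1/2})$ and $\HH^2(J_U)<\infty$.

We say that $B_\rho(y)\subset B_{1/2}$ is \emph{good} if there are constants $a_1,a_2$, with $a_1=a_2$ or $|a_1-a_2|\ge20\sqrt\rho$, and two opposite half-balls on which $U$ is within $\e_0\sqrt\rho/4$ of $a_1$ and $a_2$ respectively, outside a set of measure $\e_0\rho^3/2$.

If $B_\rho(y)$ is good, then Theorem \ref{epsreg} applies to $u_j$ in $B_{\rho r_j}(r_jy)$ for large $j$. Indeed, outside a set of measure $\e_0\rho^3$, $U_j$ is within $\e_0\sqrt\rho/2$ of $a_i$ on the $i$-th half-ball. In particular its label is constant there. We take for $b_i$ the value of $u_j$ at one such point, with $b_1=b_2$ if $a_1=a_2$. If $a_1\neq a_2$, then $|b_1-b_2|\ge10\sqrt{\rho r_j}$, whether or not the two labels agree.

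\textbf{Step 2.} \emph{The case $\HH^2(J_U)>0$.} At $\HH^2$-a.e. $y\in J_U$ the set $J_U$ has the approximate tangent plane $\nu_U(y)^\perp$, and $\int_{B_\rho(y)}|\D U|^2=o(\rho^2)$. Fix such a point and let
$$G^\pm=B_\rho(y)\cap\{z:\pm(z-y)\cdot\nu_U(y)>\e_0\rho/100\}.$$
Then $\HH^2(J_U\cap G^\pm)=o(\rho^2)$ and $\int_{G^\pm}|\D U|=o(\rho^{5/2})$. Let $a^\pm$ be a componentwise median of $U$ on $G^\pm$. Poincar\'e's inequality in $BV$, applied to the truncated positive and negative parts of the components of $U-a^\pm$, gives for $h>0$
$$|\{|U-a^\pm|>h\}\cap G^\pm|\le C\rho\Big(\frac1h\int_{G^\pm}|\D U|\,dz+\HH^2(J_U\cap G^\pm)\Big).$$
For $h=\e_0\sqrt\rho/4$ the right-hand side is $o(\rho^3)$. Moreover $a^\pm\to U^\pm(y)$ as $\rho\to0$, and these limits are different. Hence $B_\rho(y)$ is good, with $a_1\neq a_2$, for some fixed small $\rho$. For large $j$, Theorem \ref{epsreg} then provides a ball with the required properties, which is a contradiction.

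\textbf{Step 3.} \emph{The case $\HH^2(J_U)=0$.} Now $U\in H^1(B_{1/2})$, so its label is constant. If the label is zero, then $U=0$. If it is $e_l$, then $E_j^l/r_j\to B_{1/2}$ in $L^1$. We pass to the limit in Lemma \ref{frozen}, with test functions $\sqrt{r_j}\,\psi(\cdot/r_j)$, as in the proof of Lemma \ref{decay}. We find that the second component of $U$ solves a constant coefficient elliptic system. In either case $U$ is smooth, so $B_\rho(0)$ is good with $a_1=a_2=U(0)$ for small $\rho$. Theorem \ref{epsreg} gives $0\notin K_j$ for large $j$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{existence} a solution exists, and every solution is a $\Lambda$-minimizer. By Corollary \ref{range}, $\Omega$ is bounded and $K$ is compact.

We prove c) by the counting argument that turns porosity into a dimension bound, as in \cite{Ri,DF}. Let $\Sigma_r$ be the open $r$-neighborhood of $\Sigma$ and $m(r)=\HH^2(J_u\cap\Sigma_r)$. For small $r$, choose a maximal $2r$-separated subset of $\Sigma$, and let $n(r)$ be its cardinality. The balls of radius $3r$ centered at its points cover $\Sigma_r$, so $m(r)\le Cn(r)r^2$ by \eqref{upper}. The balls of radius $r$ are disjoint. By Lemma \ref{porous}, each of them contains a part of $J_u$ of area at least $c_1r^2$ lying outside $\Sigma_{c_1r/2}$. Therefore
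$$m(r)-m(c_1r/2)\ge c_1n(r)r^2\ge c\,m(r).$$
Iterating, we find $\eta>0$, depending only on $M,W,\varphi$, such that $m(r)=O(r^\eta)$ as $r\to0$. The same inequality then gives $n(r)=O(r^{\eta-2})$, which proves c).

In particular $\HH^2(\Sigma)=0$. By Definition \ref{regular}, $\HH^2(K\setminus J_u)=0$, and so $K$ has finite area and zero volume. The inclusion $\dd\Omega\subset K$ follows from the definition of $\Omega$. Conversely, $u$ does not vanish identically near any point of $K$, so $K\subset\overline\Omega\setminus\Omega$. Finally $u\in H^1(\Omega;M)$. By \eqref{upper} and Morrey's Dirichlet growth theorem, $u$ is of class $C^{0,1/2}$ locally in $\Omega$, and up to the boundary on the nematic side of each regular sheet. This proves a) and b).
\end{proof}

\end{document}
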